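\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Counterexamples to rational dilation]{A direct construction of
counterexamples to rational dilation on multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A25 (Primary), 47A20, 30H50 (Secondary)}
\keywords{dilations, spectral sets, multiply connected domains, inner
functions, representing measures}

\begin{abstract}
We give a short proof of the theorem of Dritschel and McCullough that
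rational dilation fails on every bounded triply connected domain
bounded by disjoint Jordan curves. The counterexample is a
multiplication operator on a space of dimension at most eight, whose
norm is given by a formula. The construction rests on classical
properties of the Poisson kernel. It needs no symmetry, and so applies
to domains with any number $n\ge2$ of holes, in dimension at most
$2n+4$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $R\subset\mathbb C$ is a bounded domain, $B$ is its
boundary and $X=R\cup B$. One calls $X$ a \emph{spectral set} for an
operator $T$ on a Hilbert space $\cH$ when $X$ contains $\sigma(T)$ and
$\|f(T)\|\le\sup_X|f|$ for all rational $f$ without poles in $X$. A
\emph{normal $B$-dilation} of $T$ is a normal operator $N$ on a Hilbert
space containing $\cH$, with $\sigma(N)\subset B$, such that
\[
  f(T)=P_{\cH}f(N)|_{\cH}
\]
for the same functions $f$. The existence of $N$ makes $X$ a spectral
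set for $T$, and the rational dilation problem asks about the converse.

The converse is true for the disk, by the theorem of Sz.-Nagy, and for
the annulus, by that of Agler \cite{Agler}. Agler, Harland and Raphael
\cite{AHR} found by machine computation a $4\times4$ counterexample on
a particular triply connected domain. Dritschel and McCullough
\cite{DM} showed that every triply connected domain carries a
counterexample. Their proof combines a cone separation argument with
transfer function realizations and the theta function description of
Fay's kernels on the double of $R$. Together with a theorem of Paulsen
it yields a matrix, of unspecified size. Pickering \cite{Pickering}
carried the method over to domains of higher connectivity whose double
is hyperelliptic. Dritschel, Jury and McCullough \cite{DJM} adapted it
to the Neil algebra, and suggested that hyperellipticity should not be
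needed.

We prove the theorem of \cite{DM} in the following form.

\begin{theorem}\label{thm:main}
Suppose that $R$ is triply connected and that $B$ is a union of
disjoint Jordan curves. Then some operator on a Hilbert space of
dimension at most $8$ has $X$ as a spectral set and has no normal
$B$-dilation.
\end{theorem}

In outline, the argument is as follows. We may take $R$ to be bounded
by circles and to contain $0$. We construct a $2\times2$ inner function
$F$ with $F(0)=0$, and let $\cH$ be the space of $\mathbb C^2$-valued
analytic functions modulo those of the form $Ff$ with $f(0)=0$. Three
representing measures $\nu_0,\nu_1,\nu_2$ for the point $0$ provide
coordinates on $\cH$: a class $u$ is determined by $u(0)$ and the
vectors $L_ju=\int F^*u\,d\nu_j$ (Proposition \ref{prop:coordinates}).
The same measures provide a quotient $L^2$ seminorm $q$. Multiplication
by a scalar function which is bounded by $1$ and vanishes at $0$ lowers
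$q(u)^2$ by at least $\sum|L_ju|^2$, whereas multiplying a constant
vector by $F$ does not lower it at all. This leaves room for a
perturbation. For suitable $\rho<1$ and large $t$, the norm
\[
  \|u\|^2=\rho\,|u(0)|^2+|L_0u|^2+t\,q(u)^2
\]
makes scalar multiplication contractive, while $\|Fc\|>\|c\|$ for every
nonzero constant vector $c$. The last inequality rules out a dilation.

Several ingredients come from earlier work. Dilations were tied to
matrix-valued functions by Arveson \cite{Arveson}. Functions of
positive real part with finitely many boundary poles are central to
\cite{AHR} and \cite{DM}, and our $F$ is a variant of the function
$\Psi_{\eta,t}$ of \cite{DM}, with weights chosen so that no symmetry
is required. We also take from \cite{DM} the device of representing on
$\mathbb C^2$-valued functions and testing the transpose of $F$ on the
constants. Condition (1) of Lemma \ref{lem:weights} is akin to the weak
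independence conditions by which Ball and Guerra Huam\'an \cite{BG}
describe extreme matrix measures. Quotient norms coming from families
of boundary measures are familiar in Pick interpolation
\cite{Abrahamse,CLW}. What is new is Proposition
\ref{prop:coordinates} and the norm above, which together replace the
separation argument, the realization theory and the function theory on
the double.

Section \ref{sec:function} lists the classical facts that we use. The
function $F$ is the subject of Section \ref{sec:inner}, and Theorem
\ref{thm:main} is proved in Section \ref{sec:example}. The number of
holes matters in only one lemma, and in Section \ref{sec:more} we prove
that lemma, and with it the theorem, for more than two holes.

\section{Some Function Theory on $R$}\label{sec:function}

Except in Subsection \ref{subsec:proof} and Theorem \ref{thm:more}, we
assume that $0\in R$ and that $B$ consists of disjoint circles
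$B_0,\dots,B_n$. Until Section \ref{sec:more}, $n=2$.

Write $\cO$ for the algebra of functions analytic near $X$, with the
supremum norm $\|\cdot\|_X$, and $\cO_0$ for the ideal of those
vanishing at $0$. The corresponding spaces of $\mathbb C^2$-valued
functions are $\cO^2$ and $\cO_0^2$. The Euclidean norm of
$\mathbb C^2$ is $|\cdot|$, its standard basis is $e_1,e_2$, and
vectors are identified with constant functions. For a matrix $M$ we put
$\re M=\frac12(M+M^*)$.

\subsection{The Poisson kernel}

Let $P_\zeta(z)$, for $\zeta\in B$ and $z\in R$, be the Poisson kernel
of $R$ with respect to arc length. Thus $\int_B P_\zeta\,v(\zeta)\,ds$
is the harmonic extension of a continuous function $v$ on $B$. Let
$h_j$ be the harmonic extension of the indicator function of $B_j$, and
let $Q_j$ be its outward normal derivative. The real span of
$Q_0,\dots,Q_n$ is denoted by $\cQ$. As $\sum h_j=1$, it is already
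spanned by $Q_1,\dots,Q_n$.

We use the following textbook facts. For the first three see
\cite[Chapters 1 and 4]{Fisher}, for the fourth
\cite[Lemma 3.4]{GT}, and for the fifth \cite[Section 3.6]{Ransford}.

\begin{itemize}
\item[(H1)] The harmonic extension of a real analytic function on $B$
is harmonic near $X$.

\item[(H2)] $P_\zeta(z)$ is strictly positive and is continuous in
$\zeta$. For $p\in B$, the function $P_p$ has boundary values $0$ on
$B\setminus\{p\}$, and there is a constant $a_p\ne0$ such that
$P_p(z)-\re\frac{a_p}{z-p}$ is harmonic near $X$.

\item[(H3)] For a complex measure $\mu$ on $B$, the function
$\int P_\zeta\,d\mu(\zeta)$ is the sum of an analytic and a conjugate
analytic function on $R$ if and only if $\int Q\,d\mu=0$ for all
$Q\in\cQ$.

\item[(H4)] (Hopf's lemma.) A nonconstant real function harmonic near
$X$ has strictly positive outward normal derivative wherever it attains
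its maximum over $X$, and strictly negative outward normal derivative
wherever it attains its minimum.

\item[(H5)] A bounded harmonic function on $R$ which tends to $0$ at
all but finitely many points of $B$ is identically $0$.
\end{itemize}

Statement (H3) is the usual period condition for the existence of a
harmonic conjugate, applied to the real and imaginary parts of $\mu$.
If a sum $v=f+g$ as in (H3) is harmonic near $X$, then $f$ and $g$
extend across $B$ as well, because $\partial f=\partial v$ and
$\bar\partial g=\bar\partial v$. For vector and matrix functions these
facts are applied entry by entry.

\subsection{Representing measures}

By (H2) we can fix $\epsilon>0$ so small that the measures
\begin{equation}\label{eq:nu}
  d\nu_0=P_\zeta(0)\,ds,\qquad
  d\nu_j=d\nu_0+\epsilon\,Q_j\,ds\quad(1\le j\le n)
\end{equation}
have strictly positive densities on $B$. By (H3), $\int fQ_j\,ds=0$ for
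$f\in\cO$. Hence
\begin{equation}\label{eq:represent}
  \int f\,d\nu_j=f(0)\qquad(f\in\cO,\ 0\le j\le n),
\end{equation}
and in particular each $\nu_j$ is a probability measure.

\section{A Matrix Inner Function}\label{sec:inner}

The function $F$ will be the Cayley transform of a function whose real
part is a finite sum of Poisson kernels with matrix weights.

\subsection{The weights}

\begin{lemma}\label{lem:weights}
There are a finite set $S\subset B$ and positive semidefinite
$2\times2$ matrices $W_p$, $p\in S$, with the following properties.
\begin{enumerate}
\item Vectors $x_p\in\ran W_p$ satisfy $\sum_{p\in S}Q(p)x_p=0$ for all
$Q\in\cQ$ if and only if there is a single $c\in\mathbb C^2$ with
$x_p=W_pc$ for all $p\in S$.
\item $W_{p_0}$ is invertible for some $p_0\in S$.
\item $\sum_{p\in S}P_p(0)W_p=I$.
\item The $W_p$ have no common eigenvector.
\end{enumerate}
\end{lemma}

\begin{proof}
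By (H4), $Q_j$ is strictly positive on $B_j$ and strictly negative on
the rest of $B$. Fix $p_0\in B_0$. The function
$|Q_2(p_0)|h_1-|Q_1(p_0)|h_2$ attains its maximum along $B_1$ and its
minimum along $B_2$. Its normal derivative $Q_*$ therefore satisfies
\[
  Q_*(p_0)=0,\qquad Q_*>0\text{ on }B_1,\qquad Q_*<0\text{ on }B_2.
\]
Since $Q_0(p_0)\ne0$, the functions $Q_*$ and $Q_0$ form a basis of
$\cQ$.

Choose distinct points $p_1,p_2\in B_1$ and $p_3,p_4\in B_2$, and let
$S=\{p_0,\dots,p_4\}$. Let $E_1,\dots,E_4$ be the orthogonal
projections onto the lines spanned by $e_1$, $e_2$, $e_1+e_2$,
$e_1-e_2$, so that $E_1+E_2=E_3+E_4=I$. Put
\begin{equation}\label{eq:weights}
  W_{p_k}=\frac{E_k}{|Q_*(p_k)|}\quad(1\le k\le4),\qquad
  W_{p_0}=-\sum_{k=1}^4\frac{Q_0(p_k)}{Q_0(p_0)}\,W_{p_k}.
\end{equation}
The signs of $Q_0$ make $W_{p_0}$ positive definite, which is (2).

Given $x_p\in\ran W_p$, let $y_k=|Q_*(p_k)|\,x_{p_k}\in\ran E_k$ for
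$1\le k\le4$. The equation $\sum Q_*(p)x_p=0$ reads $y_1+y_2=y_3+y_4$.
This holds exactly when there is a vector $c$, the common value of the
two sides, with $y_k=E_kc$, that is $x_{p_k}=W_{p_k}c$, for
$1\le k\le4$. In that case the equation $\sum Q_0(p)x_p=0$ reads
$x_{p_0}=W_{p_0}c$. This proves (1).

Now replace each $W_p$ by $AW_pA$, where
$A=(\sum P_p(0)W_p)^{-1/2}$. This preserves (1) and (2), and gives (3).
The ranges of $W_{p_1},\dots,W_{p_4}$ are still four distinct lines. If
$c$ were a common eigenvector, each of these lines would be
$\mathbb Cc$ or $c^\perp$. Hence (4) holds.
\end{proof}

\subsection{The Cayley transform}

By Lemma \ref{lem:weights}(1), $\sum Q(p)W_p=0$ for all $Q\in\cQ$. So
by (H3) and Lemma \ref{lem:weights}(3), there is an analytic matrix
function $G$ on $R$ with
\[
  \re G=\sum_{p\in S}P_pW_p,\qquad G(0)=I.
\]
By (H2), $G-\sum a_pW_p/(z-p)$ is analytic near $X$, and $\re G=0$ on
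$B\setminus S$. Since $\re G\ge0$, the matrix $G+I$ is invertible on
$X\setminus S$. Define
\[
  F=(G+I)^{-1}(G-I)=I-2(G+I)^{-1}.
\]

\begin{lemma}\label{lem:F}
The function $F$ is analytic near $X$ and unitary on $B$, and $F(0)=0$.
Moreover, there is a number $0<\rho<1$ such that
\begin{equation}\label{eq:rho}
  \int|\ip{c}{Fd}|\,d\nu_0\le\rho\,|c|\,|d|
  \qquad(c,d\in\mathbb C^2).
\end{equation}
\end{lemma}

\begin{proof}
Clearly $F$ is meromorphic near $X$ and $F(0)=0$. It is contractive on
$R$ because $\re G\ge0$, and so it has no pole in $X$. It is unitary on
$B\setminus S$ because $\re G=0$ there, and hence on $B$ by continuity.
Also, $(z-p_0)(G+I)$ tends to the invertible matrix $a_{p_0}W_{p_0}$ as
$z\to p_0$. Thus $(G+I)^{-1}\to0$ there, and $F(p_0)=I$.

For unit vectors $c,d$ the integrand in \eqref{eq:rho} is at most $1$.
By compactness it is enough to show that the integral never equals $1$.
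If it does, then $F(\zeta)d\in\mathbb Cc$ for every $\zeta\in B$.
Taking $\zeta=p_0$ gives $\mathbb Cd=\mathbb Cc$. So $\mathbb Cc$ is
invariant under $F(\zeta)$, and therefore under $G(\zeta)$, for all
$\zeta\in B\setminus S$. Multiplying $G(\zeta)$ by $\zeta-p$ and
letting $\zeta\to p$, we find that $\mathbb Cc$ is invariant under each
$W_p$. This contradicts Lemma \ref{lem:weights}(4).
\end{proof}

\subsection{Coordinates on a quotient}

Let $\cN=F\cO_0^2$, a submodule of $\cO^2$. For $u\in\cO^2$ and
$0\le j\le n$, set
\[
  L_ju=\int F^*u\,d\nu_j\in\mathbb C^2.
\]
From \eqref{eq:represent} we have
\begin{equation}\label{eq:L}
  L_j(Fu)=u(0)\quad(u\in\cO^2),\qquad
  L_jc=F(0)^*c=0\quad(c\in\mathbb C^2).
\end{equation}

\begin{proposition}\label{prop:coordinates}
A function $u\in\cO^2$ belongs to $\cN$ if and only if $u(0)=0$ and
$L_0u=\dots=L_nu=0$.
\end{proposition}

\begin{proof}
The conditions are necessary by \eqref{eq:L}. Suppose that they hold.
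By \eqref{eq:nu}, the harmonic extension of $F^*u|_B$ vanishes at $0$,
and $\int QF^*u\,ds=0$ for all $Q\in\cQ$. By (H1) and (H3) we can write
$F^*u=f+g$ on $B$, where $f\in\cO_0^2$, $g$ is conjugate analytic near
$X$, and $g(0)=0$. The function $w=u-Ff\in\cO^2$ satisfies
\[
  w=Fg\ \text{ on }B,\qquad w(0)=0.
\]
We show that $w=0$, so that $u=Ff\in\cN$.

Consider on $R$ the function
\[
  U=(G+I)w+(G^*+I)g,
\]
which is the sum of an analytic and a conjugate analytic function.
Since $(G+I)F=G-I$, we have $U=(G+I)(w-Fg)+(G+G^*)g$. Hence
\[
  U-2\sum_{p\in S}P_pW_p\,g(p)
  =(G+I)(w-Fg)+2\sum_{p\in S}P_pW_p\bigl(g-g(p)\bigr).
\]
The left side is harmonic in $R$, and the right side tends to $0$ at
each point of $B\setminus S$. The right side is also bounded. Indeed,
near $p\in S$ the functions $G$ and $P_p$ are $O(|z-p|^{-1})$, while
$w-Fg$ and $g-g(p)$ are smooth and vanish at $p$. By (H5),
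\[
  U=2\sum_{p\in S}P_pW_p\,g(p).
\]

Now (H3) gives $\sum Q(p)W_p\,g(p)=0$ for all $Q\in\cQ$. By Lemma
\ref{lem:weights}(1) there is $c\in\mathbb C^2$ with $W_p\,g(p)=W_pc$
for all $p\in S$. Thus $U=(G+G^*)c$, which can be rearranged as
\[
  (G+I)(w-c)=(G^*-I)c-(G^*+I)g.
\]
Here the left side is analytic, while the right side is conjugate
analytic and vanishes at $0$. So both sides are zero. Therefore $w=c$,
and $c=w(0)=0$.
\end{proof}

\section{The Counterexample}\label{sec:example}

Let $\cH=\cO^2/\cN$. We use the same letter for a function and its
class. By Proposition \ref{prop:coordinates}, the map
$u\mapsto(u(0),L_0u,\dots,L_nu)$ is well defined and injective on
$\cH$, so
\[
  \dim\cH\le2n+4.
\]
The formula $\pi(f)u=fu$ defines a unital homomorphism $\pi$ from $\cO$
to the linear operators on $\cH$. It remains to choose a norm.

\subsection{Two estimates}

Define seminorms $\ell$ and $q$ on $\cH$ by
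\[
  \ell(u)^2=\sum_{j=0}^n|L_ju|^2,\qquad
  q(u)^2=\sum_{j=0}^n\ \inf_{v\in u+\cN}\int|v|^2\,d\nu_j.
\]
The $j$th infimum is the squared norm of the projection of $u$ onto the
orthogonal complement of $\cN$ in $L^2(\nu_j;\mathbb C^2)$. So $q$
comes from a positive semidefinite Hermitian form.

\begin{lemma}\label{lem:estimates}
There is $t>0$ such that, for all $u\in\cH$ and all $\varphi\in\cO_0$
with $\|\varphi\|_X\le1$,
\begin{align}
  q(\varphi u)^2&\le q(u)^2-\ell(u)^2,\label{eq:first}\\
  |L_0(\varphi u)|^2&\le\rho\,|u(0)|^2+t\,\ell(u)^2.\label{eq:second}
\end{align}
In particular, $\ell\le q$.
\end{lemma}

\begin{proof}
Fix $j$, let $c=L_ju$, and let $v\in u+\cN$. Since $\varphi Fc\in\cN$,
the function $\varphi(v-Fc)$ represents the class $\varphi u$. Since
$c$ is the mean of $F^*v$ with respect to $\nu_j$,
\[
  \int|\varphi(v-Fc)|^2\,d\nu_j\le\int|F^*v-c|^2\,d\nu_j
  =\int|v|^2\,d\nu_j-|c|^2.
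\]
Taking the infimum over $v$ and summing over $j$ gives
\eqref{eq:first}, and hence $\ell\le q$.

By Proposition \ref{prop:coordinates}, $\ell$ is a norm on the finite
dimensional space $\{u\in\cH:u(0)=0\}$. So $q\le C\ell$ on this space
for some $C>0$. Given any $u\in\cH$, write $u=u(0)+u'$. Then
$\ell(u')=\ell(u)$ by \eqref{eq:L}, and so
\[
  |L_0(\varphi u')|\le q(\varphi u')\le q(u')\le C\ell(u).
\]
For $c,d\in\mathbb C^2$ we have
$\ip{L_0(\varphi c)}{d}=\int\varphi\,\ip{c}{Fd}\,d\nu_0$, so
$|L_0(\varphi c)|\le\rho|c|$ by \eqref{eq:rho}. These two bounds and
the convexity of the square give
\[
  |L_0(\varphi u)|^2\le\bigl(\rho\,|u(0)|+C\ell(u)\bigr)^2
  \le\rho\,|u(0)|^2+\frac{C^2}{1-\rho}\,\ell(u)^2.
\]
Take $t=C^2/(1-\rho)$.
\end{proof}

\subsection{The norm}

With this $t$, put
\begin{equation}\label{eq:norm}
  \|u\|^2=\rho\,|u(0)|^2+|L_0u|^2+t\,q(u)^2.
\end{equation}
If $\|u\|=0$, then $u(0)=0$ and $\ell(u)\le q(u)=0$, so $u=0$ in $\cH$.
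Thus \eqref{eq:norm} makes $\cH$ a Hilbert space. We apply $\pi$ to
$2\times2$ matrices entrywise, obtaining operators on $\cH\oplus\cH$,
and we write $F^{\top}$ for the transpose of $F$.

\begin{proposition}\label{prop:pi}
We have $\|\pi(f)\|\le\|f\|_X$ for all $f\in\cO$, and
$\|\pi(F^{\top})\|>1$.
\end{proposition}

\begin{proof}
If $\varphi\in\cO_0$ and $\|\varphi\|_X\le1$, then by Lemma
\ref{lem:estimates},
\[
  \|\varphi u\|^2=|L_0(\varphi u)|^2+t\,q(\varphi u)^2
  \le\rho\,|u(0)|^2+t\,q(u)^2\le\|u\|^2.
\]
Now let $f\in\cO$ with $\|f\|_X<1$, and put $a=f(0)$ and
$\varphi=(f-a)/(1-\bar af)$. We have just seen that $V=\pi(\varphi)$ is
a contraction. So is $\pi(f)=(V+aI)(I+\bar aV)^{-1}$, because
\[
  \|u+\bar aVu\|^2-\|Vu+au\|^2=(1-|a|^2)(\|u\|^2-\|Vu\|^2)\ge0.
\]
The first assertion follows by scaling.

Let $c\in\mathbb C^2$ be a unit vector. Then $q(c)^2\le n+1$, while
$q(Fc)^2\ge\ell(Fc)^2=n+1$ by \eqref{eq:L}. Using \eqref{eq:L} once
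more,
\[
  \|c\|^2\le\rho+(n+1)t<1+(n+1)t\le\|Fc\|^2.
\]
The $i$th component of $\pi(F^{\top})(e_1\oplus e_2)$ is
$\sum_kF_{ki}e_k=Fe_i$. So $\pi(F^{\top})$ sends $e_1\oplus e_2$ to the
strictly longer vector $Fe_1\oplus Fe_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}

Let $R'$ be the given domain, with boundary $B'$ and closure $X'$. By
the theorems of Koebe and Carath\'eodory \cite[Chapter 15]{Conway},
there is a conformal map of $R'$ onto a domain $R$ bounded by circles,
as in Section \ref{sec:function}, and it extends to a homeomorphism
$\kappa:X'\to X$. Let $A(X)$ be the algebra of functions continuous on
$X$ and analytic in its interior $R$, and define $A(X')$ likewise. The
complements of $X$ and $X'$ have finitely many components. So, by
Mergelyan's theorem \cite[Section II.10]{Gamelin}, the rational
functions in each of these algebras are uniformly dense in it.

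In particular, $\pi$ extends by continuity to $A(X)$, and
$\pi'(f)=\pi(f\circ\kappa^{-1})$ defines a contractive unital
homomorphism on $A(X')$. Let $T=\pi'(z)$. For $\lambda\notin X'$, the
operator $\pi'((z-\lambda)^{-1})$ is the inverse of $T-\lambda I$. Hence
$\sigma(T)\subset X'$, and $\pi'(f)=f(T)$ for rational $f$ without
poles in $X'$. Thus $X'$ is a spectral set for $T$, which acts on a
space of dimension at most $2n+4=8$.

Suppose that $T$ has a normal $B'$-dilation $N$. For a $2\times2$
matrix $\Phi$ of rational functions without poles in $X'$, the operator
$\pi'(\Phi)$ is a compression of $\Phi(N)$. By the spectral theorem,
\[
  \|\pi'(\Phi)\|\le\sup_{\zeta\in B'}\|\Phi(\zeta)\|.
\]
By density, this holds for every $2\times2$ matrix $\Phi$ over $A(X')$.
The choice $\Phi=F^{\top}\circ\kappa$, which is unitary on $B'$, gives
$\|\pi(F^{\top})\|\le1$. This contradicts Proposition \ref{prop:pi}.
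\qed

\section{Domains of Higher Connectivity}\label{sec:more}

The same construction removes the hypothesis of hyperellipticity from
the result of \cite{Pickering}.

\begin{theorem}\label{thm:more}
Suppose that $B$ consists of $n+1$ disjoint Jordan curves, where
$n\ge2$. Then some operator on a Hilbert space of dimension at most
$2n+4$ has $X$ as a spectral set and has no normal $B$-dilation.
\end{theorem}

\begin{proof}
The assumption $n=2$ was used only to prove Lemma \ref{lem:weights}, so
it suffices to prove that lemma for a domain bounded by $n+1$ circles.
Let $J=\{0,\dots,n\}\setminus\{1,2\}$, and choose $b_j\in B_j$ for
$j\in J$.

The real span of $h_1,\dots,h_n$ has dimension $n$ and contains no
nonzero constant. As $|J|=n-1$, it contains a nonconstant function
whose normal derivative $Q_*$ vanishes at every $b_j$. This function is
constant on each circle, so by (H4) its maximum and minimum can occur
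only along $B_1$ and $B_2$. Changing its sign if necessary, we have
$Q_*>0$ on $B_1$ and $Q_*<0$ on $B_2$.

Next, a nonzero real combination of the $h_k$, $k\in J$, vanishes on
$B_1\cup B_2$. It therefore attains a positive maximum or a negative
minimum along some $B_j$ with $j\in J$, and its normal derivative at
that $b_j$ is not zero. So the matrix $(Q_k(b_j))_{j,k\in J}$ is
invertible. Hence for each $j\in J$ there is such a combination whose
normal derivative $\widetilde Q_j$ satisfies
$\widetilde Q_j(b_k)=\delta_{jk}$ for $k\in J$. By (H4) this
combination has no negative minimum. It thus attains its minimum along
$B_1\cup B_2$, and $\widetilde Q_j<0$ there. The $n$ functions $Q_*$
and $\widetilde Q_j$, $j\in J$, are linearly independent, and so form a
basis of $\cQ$.

Choose $p_1,\dots,p_4$ as before, define $W_{p_1},\dots,W_{p_4}$ by
\eqref{eq:weights}, and put
\[
  S=\{p_1,\dots,p_4\}\cup\{b_j:j\in J\},\qquad
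  W_{b_j}=-\sum_{k=1}^4\widetilde Q_j(p_k)W_{p_k}.
\]
Each $W_{b_j}$ is positive definite, so (2) holds with $p_0=b_0$. For
$x_p\in\ran W_p$, the equation $\sum Q_*(p)x_p=0$ again says that
$x_{p_k}=W_{p_k}c$, $1\le k\le4$, for a single vector $c$. The equation
$\sum\widetilde Q_j(p)x_p=0$ then says that $x_{b_j}=W_{b_j}c$. This is
(1), and the last paragraph of the proof of Lemma \ref{lem:weights}
gives (3) and (4).
\end{proof}

\end{document}
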